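# Uniform dynamical Manin–Mumford and Bogomolov theorems for Hénon maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a plane polynomial automorphism of Hénon type in characteristic zero, and let $C$ be an irreducible curve. We prove that either $C$ is the fixed curve of an involution reversing an iterate of $f$, or the number of periodic points on $C$ is bounded in terms of $\deg f$ and $\deg C$ alone. This proves, and strengthens, the uniformity conjecture of Dujardin and Favre. We also prove a uniform Bogomolov theorem, with a height gap proportional to the height of $f$.

## 1. Introduction

All fields have characteristic zero. By Friedland–Milnor [FM], over an algebraically closed field, an automorphism of $\mathbb A^2$ of Hénon type (that is, of dynamical degree $>1$) is conjugate to a *normal form*
$$f=H_{r-1}\circ\dots\circ H_0,\qquad H_i(x,y)=(y,\,p_i(y)-a_ix).$$
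Here $a_i\neq0$, and $p_i$ is monic of degree $d_i\ge2$ with no term of degree $d_i-1$. The degree of $f$ is $d=\prod d_i$. The *coefficients of $f$* are the $a_i$ and the coefficients of the $p_i$.

Call an irreducible curve a *mirror* of $f$ if it is the fixed locus of a polynomial involution $\sigma$ with $\sigma f^m\sigma=f^{-m}$ for some $m\ge1$. The mirror has *complexity at most $B$* if one can take $m\le B$ and $\deg\sigma\le B$. A mirror contains infinitely many periodic points [DF, Proposition 7.1], and its existence forces $\operatorname{Jac}(f)$ to be a root of unity.

### Previous results

Dujardin and Favre conjectured that mirrors are the only irreducible curves with infinitely many periodic points [DF, Conjecture 1]. Gauthier and Zhang [GZ] recently proved this, together with a Bogomolov version for each individual pair $(f,C)$ over a number field. Dujardin and Favre also proposed a uniform statement.

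**Conjecture** ([DF, Conjecture 2]). *If $f$ is a complex automorphism of Hénon type with $|\operatorname{Jac}(f)|\ne1$, then the number of periodic points on a curve $C$ is bounded in terms of $\deg C$, $\deg f$ and $\operatorname{Jac}(f)$.*

They obtained a bound depending on $f$ and $\deg C$ when $f$ is defined over a number field and $|\operatorname{Jac}(f)|_v\neq1$ at an archimedean place [DF, Theorem A″]. Y. Zhang [Z] obtained uniform bounds, outside finitely many parameters, in one-parameter families satisfying a non-degeneracy hypothesis. For products of one-dimensional maps, uniform results are due to Gong–Yap [GY] and Ji–Yap [JY].

### New results

**Theorem A.** *For all $d,D$ there is a constant $B=B(d,D)$ with the following property. Let $f$ be an automorphism of Hénon type of degree at most $d$ over an algebraically closed field of characteristic zero. If an irreducible curve of degree at most $D$ contains more than $B$ periodic points of $f$, then it is a mirror of complexity at most $B$.*

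In particular, if $\operatorname{Jac}(f)$ is not a root of unity, every curve of degree at most $D$ contains at most $DB$ periodic points. This proves the conjecture, with a bound independent of the Jacobian. Theorem A also covers all remaining Jacobians, and makes the theorem of [GZ] uniform.

Let $h$ be the absolute logarithmic Weil height. For a normal form $f$ over $\overline{\mathbb Q}$, let $h(f)$ be the affine height of its tuple of coefficients. Kawaguchi's canonical height is $\hat h_f=\hat h^++\hat h^-$, where $\hat h^\pm(z)=\limsup_n d^{-n}h(f^{\pm n}z)$. It vanishes at periodic points.

**Theorem B.** *For all $d,D$ there are $B$ and $\epsilon>0$ with the following property. Let $f$ be a normal form of degree $d$, and $C$ an irreducible curve of degree at most $D$, both over $\overline{\mathbb Q}$. If*
$$\#\{z\in C(\overline{\mathbb Q}):\ \hat h_f(z)\le\epsilon\max(1,h(f))\}>B,$$
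*then $C$ is a mirror of complexity at most $B$.*

Our proof does not give explicit constants.

### Method

We start from the mechanism by which Bera and Verma [BV, §4] prove the rigidity of the escaping set. They write a hypothetical symmetry in Böttcher coordinates and rescale it by the dynamics. They then restrict to a line, obtain a global function tending to zero at infinity, and apply Liouville's theorem.

We apply this mechanism to the transition series between the forward and backward Böttcher coordinates along $C$. If this series is a monomial at every branch at infinity, a Liouville argument produces the involution (§3). Heights show that it is a monomial, or else has coefficients of negligible height (§4). A non-archimedean argument excludes the second possibility (§5).

A passage from a Böttcher relation to an involution, through a surface in $\mathbb A^4$, appears in [GZ], where it uses Xie's algebraicity criterion. Our version uses Runge's method and allows arbitrary constants in the relation, which we need. Ultrafilters were used for dynamical uniformity in [GY], and the limit height of §4 comes from the theory of globally valued fields of Ben Yaacov and Hrushovski. We use no equidistribution theorem.

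## 2. Böttcher expansions along a curve

Let $f$ be a normal form over an algebraically closed field $K$. Extend $p_n,a_n,d_n$ periodically to $n\in\mathbb Z$, and define polynomials $y_n$ by
$$y_{-1}=x,\qquad y_0=y,\qquad y_{n+1}=p_n(y_n)-a_ny_{n-1}.\tag{1}$$
Then $f^n=(y_{rn-1},y_{rn})$. For $n\geq0$, put $N_n=d_0\cdots d_{n-1}$.

**Lemma 1.** *Let $E$ be an irreducible curve of degree $D$, and let $\delta_n\geq0$ be the pole order of $y_n$ at a branch of $E$ at infinity. Then $\delta_{n+1}=d_n\delta_n>0$ for $n\ge D$. Moreover, $\deg f^{n}(E)\ge2^{|n|-D}$ for all $n\in\mathbb Z$.*

*Proof.* If $\delta_n\ge\max(1,\delta_{n-1})$, then $\delta_{n+1}=d_n\delta_n$, and this condition persists. Otherwise $\delta_n\le\max(0,\delta_{n-1}-1)$. Two consecutive $\delta_n$ cannot vanish, since $(y_{n-1},y_n)$ is a coordinate system. As $\delta_{-1}\le D$, the condition holds for some $0\le n\le D$. This proves the first assertion, and the second for $n\ge0$. For $n<0$, run (1) backwards. ∎

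Put $w_n=y_{n+1}/y_n^{d_n}-1$ and $\mathcal R=K[[x/y,1/y]]$. By induction, $y_n\in y^{N_n}(1+y^{-1}\mathcal R)$ and $w_n\in y^{-N_n}\mathcal R$ for $n\geq 0$. The Böttcher function of Hubbard and Oberste-Vorth [HO] is therefore defined formally by
$$\varphi_f=y\prod_{n\ge0}(1+w_n)^{1/N_{n+1}}\in y(1+y^{-1}\mathcal R).\tag{2}$$
It satisfies $\varphi_f\circ f=\varphi_f^d$. The formal inverse function theorem gives a power series $\lambda_f$ with
$$y=\varphi_f\cdot\lambda_f(x/\varphi_f,\,1/\varphi_f).\tag{3}$$

Let $C$ be an irreducible curve, $\nu:X^\circ\to C$ its normalization, and $X$ the smooth completion of $X^\circ$. Choose a normal form $g=\psi f^{-1}\psi^{-1}$; it also has degree $d$. Primes will denote objects attached to $g$. Fix a large $n_0$ and put
$$\iota=f^{n_0}\nu,\qquad \iota'=g^{n_0}\psi\nu,\qquad (v_n,u_n)=f^n\iota,\qquad (v'_n,u'_n)=g^n\iota'.$$
By Lemma 1, for all $n\ge0$ these four functions have poles at every $b\in X\setminus X^\circ$. The pole order of $u_n$ is at least twice that of $v_n$, and likewise for $u_n',v_n'$.

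Fix such a point $b$, and let $\alpha,\alpha'\ge1$ be the pole orders of $u_0,u_0'$. Choose a formal uniformizer $\tau$ at $b$ so that
$$\varphi_f\circ\iota=\tau^{-\alpha},\qquad \varphi_g\circ\iota'=\theta(\tau)=\gamma\,\tau^{-\alpha'}\exp(\ell(\tau)),\tag{4}$$
where $\gamma\in K^\times$ and $\ell\in\tau K[[\tau]]$. By (2),
$$u_n=\tau^{-\alpha d^n}\bigl(1+O(\tau^{d^n})\bigr),\qquad u'_n=\theta^{d^n}\bigl(1+O(\tau^{d^n})\bigr).\tag{5}$$
We call $b$ *monomial* if $\ell=0$.

## 3. The Liouville argument

**Proposition 2.** *If every point of $X\setminus X^\circ$ is monomial, then $C$ is a mirror of $f$.*

*Proof.* By the Lefschetz principle we may work over $\mathbb C$. Let $F=f\times f^{-1}$, $\Gamma=\{(z,z):z\in C\}$ and $\Gamma_n=F^n(\Gamma)$. By Lemma 1, $\deg\Gamma_n\to\infty$.

*Step 1: for large $n$, the curve $\Gamma_n$ lies on a hypersurface of bounded degree.*

At a point $b$ at infinity, put
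$$t=\tau^{d^n},\qquad \xi=t^\alpha v_n,\qquad \xi'=\gamma^{-d^n}t^{\alpha'}v'_n.$$
Each has order at least $d^n/2$ in $\tau$. Let $e$ bound $\alpha$ and $\alpha'$ over all $b$. By (3) and (4), for any polynomial $P$ in four variables of degree at most $N$, the expression
$$t^{eN}P(v_n,u_n,v_n',u_n')$$
is given by a power series in $t,\xi,\xi'$ whose coefficients are linear in $P$.

Require that, at every $b$, all terms of total degree at most $2eN$ vanish. This imposes $O(N^3)$ linear conditions on $\binom{N+4}4$ unknowns. So for some $N$ independent of $n$ there is a solution $P_n\ne0$.

The function $P_n(v_n,u_n,v'_n,u'_n)$ is regular on $X^\circ$. At every point at infinity its order is at least $(2eN+1)d^n/2-eNd^n>0$. By Liouville's theorem it vanishes identically. Composing $P_n$ with $\mathrm{id}\times\psi$ gives a hypersurface of bounded degree containing $\Gamma_{n+n_0}$.

*Step 2: $\Gamma$ lies on an irreducible surface $S$ with $\sup_{n\ge0}\deg F^n(S)<\infty$.*

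Choose irreducible hypersurfaces $Y_n\supset\Gamma_n$ of degree at most $N'$. Fix $k$ with $2^{k-N'}>N'$. Some slice of $Y_n$ by a plane $\mathbb A^2\times\{z\}$ or $\{z\}\times\mathbb A^2$ is a curve. Lemma 1, applied to a component of that curve, gives $\deg F^k(Y_n)>N'$. Hence $Y_n\ne F^{-k}(Y_{n+k})$.

Thus $\Gamma_n$ lies on a component $S_n$ of $Y_n\cap F^{-k}(Y_{n+k})$, which is a surface of bounded degree. Both $F(S_n)$ and $S_{n+1}$ contain $\Gamma_{n+1}$. By Bézout's inequality they coincide for large $n$. Take $S=F^{-n}(S_n)$ for such an $n$.

*Step 3: $S$ is the graph of an automorphism.*

The first projection $S\to\mathbb A^2$ is dominant, since otherwise $\deg f^n(C)$ would be bounded. Let $\Delta(S)$ be the smallest closed set outside which this projection is finite étale.

The set $\Delta(S)$ lies on a curve of degree bounded in terms of $\deg S$: take the leading coefficients and discriminants of the minimal polynomials of the last two coordinates over $\mathbb C[x,y]$. Since $\Delta(F^nS)=f^n\Delta(S)$, Lemma 1 shows that $\Delta(S)$ is finite.

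The complement of a finite set in $\mathbb C^2$ is simply connected. So over this complement $S$ is the graph of a morphism, which extends to a polynomial map $\sigma$. The same argument for the second projection shows that $\sigma$ is an automorphism. It fixes $C$ pointwise, and $\deg(f^{-n}\sigma f^{-n})$ is bounded for $n\ge0$.

*Step 4: $\sigma$ is a reversing involution.*

We use the following theorem of Lamy [L, §4]: two automorphisms of Hénon type whose axes in the Bass–Serre tree of $\operatorname{Aut}(\mathbb C^2)$ have unbounded intersection have a common nonzero power.

Let $g_1=f^{-1}$ and $g_2=\sigma f\sigma^{-1}$. The maps $g_1^ng_2^{-n}$, $n\geq0$, have bounded degree, hence bounded length in the amalgamated product. So for a vertex $o$ of the tree, $g_1^{-n}o$ and $g_2^{-n}o$ stay at bounded distance. The two axes therefore have the same repelling end. Lamy's theorem and a comparison of dynamical degrees give $\sigma f^m\sigma^{-1}=f^{-m}$ for some $m\geq1$.

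Now $\sigma^2$ commutes with $f^m$, so it fixes the infinitely many curves $f^{mj}(C)$ pointwise. Hence $\sigma^2=\mathrm{id}$, and clearly $\sigma\neq\mathrm{id}$. Plane polynomial involutions are linearizable, so the fixed locus of $\sigma$ is irreducible and equals $C$. ∎

## 4. Heights

### 4.1. Two estimates over $\overline{\mathbb Q}$

**Lemma 3.** *For a normal form $f$ and all $n\in\mathbb Z$,*
$$h(f^nz)\le d^{|n|}\hat h_f(z)+h(f)+\log 2d.$$

*Proof.* At a place $v$, let $R$ be the maximum of $1$ and the absolute values of the coefficients of $f$, multiplied by $2d$ if $v$ is archimedean. Suppose $|y_j|>R$ and $|y_j|\ge|y_{j\mp1}|$. Then (1) gives $|y_{j\pm1}|\ge|y_j|^{d_j}/R$. Hence $|y_{j\pm1}|\ge|y_j|$ and $|y_{j\pm1}|/R\ge(|y_j|/R)^{d_j}$. Starting from the larger coordinate of $z$, we obtain for $m\geq0$
$$\log^+\|z\|_v\le d^{-m}\bigl(\log^+\|f^mz\|_v+\log^+\|f^{-m}z\|_v\bigr)+\log R.$$
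Sum over $v$ and let $m\to\infty$ to get the case $n=0$. Then use $\hat h_f\circ f^n\le d^{|n|}\hat h_f$. ∎

The next lemma is a version of S. Zhang's essential minimum inequality that needs only finitely many points.

**Lemma 4.** *There is an absolute constant $c_0$ with the following property. Suppose an irreducible plane curve of degree $\delta$ contains more than $2\delta^2$ affine points of height at most $w$. Then its points at infinity $q_1,\dots,q_\delta$, counted with intersection multiplicity, satisfy*
$$\sum h(q_i)\le c_0\,\delta\,(w+1).$$

*Proof.* All implied constants here are absolute, and heights of vectors are projective. Let $P$ be an equation of the curve and $P_\delta$ its top homogeneous part. Let $\mathcal P_j$ be the space of polynomials of degree at most $j$. Put $m=\dim\mathcal P_\delta$ and $M=\dim\mathcal P_{2\delta}\le4m$.

By Bézout's theorem, the subspace $P\cdot\mathcal P_\delta\subset\mathcal P_{2\delta}$ is cut out by evaluation at $M-m$ of the given points. Up to signs and a common factor, its Plücker vector $\pi$ consists of the maximal minors of the evaluation matrix. Thus
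$$h(\pi)\le2\delta w(M-m)+\log (M-m)!=O(m\delta(w+1)).$$

For $\xi^{\delta+1}=1$, define $L_\xi:\mathcal P_{2\delta}\to\mathcal P_\delta$ as follows: substitute $y+\xi x$ for $y$, keep the monomials divisible by $x^\delta$, and divide by $x^\delta$. The endomorphism $Q\mapsto L_\xi(PQ)$ of $\mathcal P_\delta$ has determinant $P_\delta(1,\xi)^m$. Indeed, the substitution is unipotent. Multiplication by $P(x,y+\xi x)$, followed by truncation and division, is triangular for the graded lexicographic order with $x>y$, with diagonal entries $P_\delta(1,\xi)$.

By Cauchy–Binet, $P_\delta(1,\xi)^m$ is a linear combination of the at most $2^M$ coordinates of $\pi$. The coefficients are algebraic integers whose conjugates have modulus at most $m!\,4^{\delta m}$. So the vector $(P_\delta(1,\xi))_\xi$ has height $O(\delta(w+1))$. By finite Fourier inversion, so does $P_\delta$. Gelfond's inequality $\sum h(q_i)\le h(P_\delta)+O(\delta)$ completes the proof. ∎

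### 4.2. The limit of a sequence of counterexamples

Suppose Theorem B fails for some $d,D$. Then there are pairs $(f_j,C_j)$ with the following properties, where $h_j=\max(1,h(f_j))$:

- $C_j$ is not a mirror of $f_j$ of complexity at most $j$;
- the set $\Sigma_j=\{z\in C_j:\hat h_{f_j}(z)\le h_j/j\}$ has more than $j$ elements.

We may assume that $\deg C_j$ and $(d_0,\dots,d_{r-1})$ are constant.

Fix a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$. For a finite tuple $a=(a_j)_j$ over the ultrapower of $\overline{\mathbb Q}$, define, using the affine height,
$$\mathsf h(a)=\lim_{\mathcal U}h(a_j)/h_j.$$
Define $\mathsf h$ on projective points in the same way. By the usual height inequalities, the elements with $\mathsf h<\infty$ form an algebraically closed field $K$.

Let $f,C,\Sigma$ be the ultraproducts of $f_j,C_j,\Sigma_j$. Then $f$ is a normal form over $K$, the curve $C$ is irreducible, and $\Sigma\subset C$ is infinite. Lemma 3 gives
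$$\mathsf h(f^nz)\le1+\log2d\qquad(z\in\Sigma,\ n\in\mathbb Z).\tag{6}$$
In particular $\Sigma\subset K^2$, so $C$ is defined over $K$. Being a mirror of a given complexity is a first-order condition. By Łoś's theorem, **$C$ is not a mirror of $f$.**

Apply §2 to $(f,C)$. After removing singular points, regard $\Sigma$ as a subset of $X^\circ$. For a finite tuple $\rho$ of elements of $K(X)$, put
$$\|\rho\|=\limsup_{z\in\Sigma}\mathsf h(\rho(z)),$$
where the limsup is taken along the cofinite filter. By (6), $\|\rho\|$ is finite, and $\|u_n\|$ and $\|u_n'\|$ are bounded independently of $n$.

By Proposition 2, there is a point $b$ at infinity with $\ell\ne0$. Fix it. The next lemma says that $b$ behaves like a point of $\Sigma$, for rational functions of every degree.

**Lemma 5.** *There is a constant $\kappa$ such that $\mathsf h(\rho(b))\le\kappa(1+\|\rho\|)$ for every $\rho\in K(X)$ regular at $b$.*

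*Proof.* Consider $\Phi=(1:u_n:\rho u_n):X\to\mathbb P^2$, and let $E$ be the pullback of the line at infinity. We have $\Phi(b)=(0:1:\rho(b))$. Infinitely many points of the image have $\mathsf h\le\|u_n\|+\|\rho\|+1$.

Lemma 4 involves only finitely many points, and $h_j\geq1$, so it passes to the limit. Multiplying its conclusion by the degree of $\Phi$ onto its image gives
$$\operatorname{mult}_b(E)\,\mathsf h(\rho(b))\le c_0\deg(E)\,(\|u_n\|+\|\rho\|+2).$$
Here $\operatorname{mult}_b(E)=\alpha d^n$ and $\deg E\le d^n\deg u_0+\deg\rho$. Let $n\to\infty$. ∎

The functions $(u_n')^\alpha u_n^{-\alpha'}$ have bounded norm and take the value $\gamma^{\alpha d^n}$ at $b$. Lemma 5 therefore gives $\mathsf h(\gamma)=0$. Put $t_n=\gamma^{-\alpha d^n}(u_n')^\alpha u_n^{-\alpha'}$. Then $\|t_n\|$ is bounded, and (5) gives
$$t_n\equiv\exp(\alpha d^n\ell)\pmod{\tau^{d^n}}.\tag{7}$$

**Lemma 6.** $\lim_{\mathcal U}h_j=\infty$.

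*Proof.* Choose $\rho\in K(X)$ with $\rho\ell=1+O(\tau)$. The functions $\rho(t_n-1)$ have bounded norm. For large $n$ they take the value $\alpha d^n$ at $b$, by (7). So $\mathsf h(\alpha d^n)=\log(\alpha d^n)/\lim_{\mathcal U}h_j$ is bounded in $n$. ∎

Consequently
$$K_0=\{a\in K:\mathsf h(a)=0\}$$
is an algebraically closed subfield of $K$. Since $\mathsf h(f)=1$, **some coefficient of $f$ lies outside $K_0$.**

### 4.3. The transition series is defined over $K_0$

**Lemma 7.** $\ell\in K_0[[\tau]]$.

*Proof.* We use two rules for tuples. First, a tuple of $K_0$-linear combinations of $1$ and the $\rho_i$ has norm at most $\|(\rho_i)\|$. Second, a tuple of products $\rho_i\tilde\rho_j$ has norm at most $\|(\rho_i)\|+\|(\tilde\rho_j)\|$.

Call $\phi\in\tau K[[\tau]]$ *light* if for every $m\ge2$ there are $\rho_0,\dots,\rho_{m-1}\in K(X)$ with
$$\rho_j\equiv\phi^j\pmod{\tau^m},\qquad \|(\rho_0,\dots,\rho_{m-1})\|=O(\log m).$$
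The implied constant may depend on $\phi$. To prove that $\phi$ is light, it suffices to approximate in this way the series $\exp(jq\phi)$, $0\le j<m$, for some integer $q=q(m)\ge1$. Indeed, modulo $\tau^m$, every power of $\phi$ is a polynomial over $\mathbb Q$ of degree less than $m$ in $\exp(q\phi)-1$.

Given $m$, let $n$ be minimal with $d^n\ge m$, and put $q=\alpha d^n$. Write each $0\le j<m$ in base $d$ as $j=\sum j_id^i$, and set
$$T_j=\prod_i t_{n+i}^{j_i},\qquad U_j=\prod_iu_{n+i}^{j_i}.$$
These monomials involve $O(\log m)$ functions of bounded norm, with exponents less than $d$. So both tuples $(T_j)$ and $(U_j)$ have norm $O(\log m)$. By (5) and (7),
$$T_j\equiv\exp(jq\ell)\pmod{\tau^m},\qquad U_j=\tau^{-qj}(1+O(\tau^m)).$$
In particular, $\ell$ is light.

*Claim.* Suppose $\phi=c\,\tau^k\exp(\chi)$ is light, where $c\neq0$, $k\geq1$ and $\chi\in\tau K[[\tau]]$. Then $c\in K_0$ and $\chi$ is light.

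Let $\rho$ approximate $\phi^q$ modulo $\tau^{kq+1}$, with $\|\rho\|=O(\log q)$. Then $(\rho u_n^k)(b)=c^q$. Lemma 5 gives $q\,\mathsf h(c)=O(\log q)$, and letting $m\to\infty$ shows that $c\in K_0$.

Next let $\rho_i$ approximate $\phi^i$ modulo $\tau^{m'}$, where $m'=kqm+m=O(m^2)$. Then
$$c^{-qj}\rho_{qj}\,U_j^k\equiv\exp(jq\chi)\pmod{\tau^m}\qquad(0\le j<m).$$
The tuple on the left has norm $O(\log m)$. This proves the claim.

It follows by induction on $m$ that every light series is congruent modulo $\tau^m$ to an element of $K_0[[\tau]]$: the assertion for $\chi$ modulo $\tau^m$ gives it for $\phi$ modulo $\tau^{m+1}$. ∎

## 5. A constant transition series forces integrality

Let $\Omega$ be an algebraically closed, spherically complete non-archimedean field with $|\Omega^\times|=\mathbb R_{>0}$. Let $K_0\subset\Omega$ be an algebraically closed, trivially valued subfield. In particular, nonzero integers have absolute value $1$.

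**Proposition 8.** *Consider the data of §2 over $\Omega$. Suppose that at some point $b$ at infinity, $\gamma\in K_0$ and $0\ne\ell\in K_0[[\tau]]$. Then all coefficients of $f$ have absolute value at most $1$.*

We use the following standard facts on the Berkovich curve $X^{\rm an}$; see [BPR].

- Over $\Omega$, every nonclassical point has type 2. These points form a complete space for the path metric.
- Each direction at a type 2 point $z$ is represented by an annulus $\{0<\log|T|<s_*\}$ in $X^{\circ,\rm an}$. Its skeleton is parametrized by $s=\log|T|$, and tends to $z$ as $s\to0$.
- For a nonzero analytic function $P$ on this annulus, $\log|P|$ is convex in $s$, with integer slopes.
- For a nonzero rational function $P$, the outgoing slopes of $\log|P|$ at $z$ sum to zero.
- All but finitely many directions at $z$ are open discs in $X^{\circ,\rm an}$. In these directions, $\log|P|$ has slope at most $0$ for every $P$ regular on $X^\circ$.

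*Proof.* From now on, $y_n$ and $w_n$ denote their pullbacks by $\iota$.

*Step 1: the Green function.*

Choose $R>1$ bounding the coefficients of $f$. For $n\geq0$, put
$$V_n=\{|y_n|>\max(R,|y_{n-1}|)\}\subset X^{\circ,\rm an}.$$
On $V_n$ we have $|w_n|\le R/|y_n|<1$, so $|y_{n+1}|=|y_n|^{d_n}$ and $V_n\subset V_{n+1}$. Since $p_n$ has no term of degree $d_n-1$, we also have, for $n\geq1$,
$$|w_n|\le R|y_n|^{-3/2}\quad\text{on }V_{n-1}.\tag{8}$$

Define $G=N_n^{-1}\log|y_n|$ on $V_n$, and $G=0$ outside $\bigcup V_n$. The set $V_0$ contains punctured neighbourhoods of the points at infinity, so its complement is compact. Choose $A\geq\log R$ bounding $\log|y_{-1}|$ there.

Outside $V_n$, induction gives $\log|y_j|\le A$ for $-1\le j\le n$. On $V_{j+1}\setminus V_j$, equation (1) then gives $G\le A/N_j$. Hence
$$\{N_nG>A\}\subset V_n,\qquad \max(N_nG,A)=\max(\log|y_n|,A).\tag{9}$$
Thus $G$ is continuous, and convex along skeleta of annuli. Define $G'$ in the same way from $g$ and $\iota'$.

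*Step 2: there is a type 2 point $z$ with $G(z)=0$ at which $G$ has a positive outgoing slope.*

Let $O$ be the component of $\{G>0,\ G'>0\}$ containing a punctured neighbourhood of $b$. Let $k\geq1$ be the order of $\ell$. We first show that on $O$,
$$G'=(\alpha'/\alpha)G,\qquad\text{and the slopes of $G$ lie in }(\alpha/k)\mathbb Z.\tag{10}$$

Fix $n$ and put $q=\alpha d^n$. The product (2) defines an analytic function $Z=\varphi_f\circ f^n\iota$ on $V_{rn}$, with $\log|Z|=d^nG$. Define $Z'$ similarly. Both are meromorphic at $b$, with expansions $\tau^{-q}$ and $\theta^{d^n}$. Let $O_n$ be the component of their common domain adjacent to $b$. These open sets increase to $O$.

Define $Q\in K_0((S))[Y]$ by
$$Q(\tau^q,Y)=\prod_{\xi^q=1}\bigl(Y-\theta(\xi\tau)^{d^n}\bigr).$$
Its coefficients converge for $0<|S|<1$, because $K_0$ is trivially valued. The analytic function $Q(1/Z,Z')$ vanishes near $b$, hence on $O_n$.

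At each point of $O_n$ there is therefore an element $t$, in a finite extension of the completed residue field, with $Z=t^{-q}$ and $Z'=\theta(t)^{d^n}$. Then $\log|t|=-G/\alpha$ and $|\theta(t)|=|t|^{-\alpha'}$, which gives the first part of (10). Moreover,
$$\log\bigl|\gamma^{-q}(Z')^\alpha Z^{-\alpha'}-1\bigr|=\log|\exp(q\ell(t))-1|=k\log|t|=-kG/\alpha.$$
The left side has integer slopes, which gives the second part.

Start at a type 2 point near $b$ where $G$ has a nonzero slope. Take a maximal path in $O$, parametrized by length, along which $G$ decreases at rate at least $\alpha/k$. Its length is finite, so it has a limiting endpoint $z$ of type 2. The slope of $G$ at $z$, back along the path, is positive.

If $G(z)>0$, then $G'(z)>0$ by (10), so $z\in O$. The slopes of $G$ at $z$ then sum to zero. By (10) one of them is at most $-\alpha/k$, and the path extends. Hence $G(z)=0$.

*Step 3: $\limsup_n\log|y_n(z)|\le0$.*

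Suppose instead that $\log|y_n(z)|\ge2\eta>0$ for all $n$ in an infinite set $I$. Fix a direction at $z$, with annulus coordinate $T$. On its skeleton, write $L_n(s)=\log|y_n|$. Dots denote right derivatives. Put $\beta=\dot G(0)\ge0$. We claim that
$$\limsup_{n\in I}\dot L_n(0)/N_n\le-\beta/2.\tag{11}$$

If $\beta=0$, convexity and (9) bound the left side by $G(s)/s$ for every small $s>0$. Let $s\to0$.

Suppose $\beta>0$, and put $s_n=2A/(\beta N_n)$. Since $G(s)\ge\beta s$, equation (9) gives
$$L_n=N_nG\ \text{ on }[s_n,s_*),\qquad L_n(s_n)\to2A.\tag{12}$$
Fix a power $\Lambda=d^i>\max(1,2A/\eta)$, and put $m=n+ri$. Then $N_m=\Lambda N_n$ and $s_m=s_n/\Lambda$. For large $n\in I$ there are two cases.

If $L_n(s_m)\le\eta$, convexity gives $\dot L_n(0)\le-\eta/s_m\le-\beta N_n$.

If $L_n(s_m)>\eta$, then convexity, (12) and $2A/\Lambda<\eta$ give
$$\dot L_n(s_m)\le\frac{L_n(s_n)-\eta}{s_n-s_m}<\beta N_n,\qquad \dot L_m(s_m)\ge\beta N_m.$$
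Let $\partial=T\,d/dT$, and consider the analytic function
$$W=\Lambda y_m\,\partial y_n-y_n\,\partial y_m.$$
Just to the right of $s_m$, the dominant Laurent monomials of $y_n$ and $y_m$ have exponents $\dot L_n(s_m)$ and $\dot L_m(s_m)$. The integer $\Lambda\dot L_n(s_m)-\dot L_m(s_m)$ is nonzero, so it has absolute value $1$. Hence $\log|W|=L_n+L_m>0$ there.

Now fix $s\in(0,s_*)$. For large $n$ the corresponding point lies in $V_{n-1}$. By (8), $y_m/y_n^\Lambda=1+w$ with $|w|\le R|y_n|^{-3/2}$ at this point. We have $W=-y_ny_m\,\partial w/(1+w)$, and $|\partial w|\le|w|$ on the skeleton. Therefore
$$\log|W|(s)\le(N_m-N_n/2)\,G(s)+\log R.$$
Convexity of $\log|W|$ yields
$$\dot L_n(s_m)+\beta N_m\le\frac{(N_m-N_n/2)\,G(s)+\log R}{s-s_m}.$$
Divide by $N_n$, let $n\to\infty$, and then let $s\to0$. Since $\dot L_n(0)\le\dot L_n(s_m)$, this proves (11).

Choose a finite set of directions at $z$ containing all those that are not discs in $X^{\circ,\rm an}$, and one with $\beta>0$. By (11), the sum of the slopes of $\log|y_n|$ in these directions is negative for large $n\in I$. All other slopes are at most $0$. This contradicts the fact that the slopes sum to zero.

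*Step 4: integrality.*

Take a direction with $\beta>0$. By (12), the convex functions $\lambda\mapsto L_n(\lambda/(\beta N_n))$ converge to $\lambda$ for $\lambda\ge2A$. By Step 3, their limsup at $0$ is at most $0$. Convexity forces them to converge to $\lambda$ for every $\lambda\ge0$.

Let $n\to\infty$ in a fixed class $j$ modulo $r$. Write $p_j=\sum c_iy^i$, and evaluate (1) at $s=\lambda/(\beta N_n)$. The logarithm of the absolute value of the left side tends to $d_j\lambda$. For the nonzero terms on the right, the corresponding limits are
$$\log|c_i|+i\lambda\qquad\text{and}\qquad\log|a_j|+\lambda/d_{j-1}.$$
These are pairwise distinct for all but finitely many $\lambda$. For such $\lambda$, the ultrametric inequality shows that each is at most $d_j\lambda$. Letting $\lambda\to0$ gives $|c_i|\le1$ and $|a_j|\le1$. ∎

## 6. Proofs of the theorems

*Proof of Theorem B.* If the theorem fails, §4 gives algebraically closed fields $K_0\subset K$, a pair $(f,C)$ over $K$, and a point $b$ at infinity with $\gamma\in K_0$ and $0\ne\ell\in K_0[[\tau]]$. It also gives a coefficient $a$ of $f$ outside $K_0$.

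Since $a$ is transcendental over $K_0$, there is an absolute value on $K_0(a)$, trivial on $K_0$, with $|a|>1$. Extend it to $K$, and embed $K$ in a field $\Omega$ as in §5. Proposition 8 gives $|a|\le1$, a contradiction. ∎

*Proof of Theorem A.* For normal forms over $\overline{\mathbb Q}$, apply Theorem B. For each fixed $n$, consider the statement: an irreducible curve of degree at most $D$ containing more than $B$ fixed points of $f^n$ is a mirror of complexity at most $B$. This is a first-order statement about normal forms $f$ of degree at most $d$. It therefore holds over every algebraically closed field of characteristic zero, with the same $B$. Any finite set of periodic points is fixed by some $f^n$, so the theorem holds for normal forms.

A general $f$ of Hénon type is brought to normal form by cyclically reducing its reduced word in affine and elementary maps, and then making an affine change of coordinates [FM, §2]. The degree of a reduced word is the product of the degrees of its factors. So the normal form, the conjugating map and its inverse all have degree at most $\deg f$. The conjugation thus changes $\deg C$ and $\deg\sigma$ by bounded factors, and the theorem follows. ∎
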